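\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SO}{\mathrm{SO}(3)}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\GN}{\Gamma_{\mathrm N}}
\newcommand{\GD}{\Gamma_{\mathrm D}}

\title{Parameter Reconstruction in Linear Elasticity:\\ A Direct Method for Non-Smooth Lam\'e Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
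\maketitle

\begin{abstract}
We give a direct method that reconstructs both Lam\'e parameters of a three-dimensional isotropic elastic body from its Neumann-to-Dirichlet operator. The parameter $\lambda$ need only be bounded and measurable, and the shear modulus $\mu$ is required to have a Lipschitz gradient. There is no smallness or sign condition on their variation. The method consists of linear problems, limits and explicit formulas. At this regularity, uniqueness is new as well. We also recover the interior of an inclusion from measurements on a part of the boundary and, from data at one frequency, a bounded measurable density.
\end{abstract}

\section{Introduction and problem statement}

Elastography and nondestructive testing try to infer the stiffness inside a body from the response of its surface to loads. For an isotropic material, this means recovering the two Lam\'e parameters. In two dimensions, uniqueness for smooth parameters was shown in \cite{IY}. In three dimensions, the classical results \cite{NU,ER} require a nearly constant shear modulus. This restriction was removed in 2026, for smooth parameters, by OpenAI \cite{OA1} and independently by Diao and Durdiev \cite{DD1}. Logarithmic stability followed in \cite{DD2}, and \cite{DDDZ} treats the time-harmonic problem with Lam\'e parameters in $C^{16}$ and a density in $C^{15}$. These results compare two bodies with equal or nearly equal data, and they exclude discontinuous materials.

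A second line of work admits discontinuities. It covers parameters that are constant on the cells of a known partition \cite{BFV}, and it finds the outer shape of inclusions by the probe method \cite{Ike} or by the monotonicity method of Eberle and Harrach \cite{EH}, see also \cite{GHP}. The monotonicity tests need sign conditions, and they do not resolve the material inside the outer shape. For the conductivity equation, Nachman \cite{Na} and Novikov \cite{No} showed how to compute a general smooth coefficient from the data. To our knowledge, no such method was available in three-dimensional elasticity, even for smooth parameters.

In this paper we give such a method, and we prove that it recovers every strongly convex pair
\[
(\lambda,\mu)\in L^\infty(\Omega)\times C^{1,1}(\overline\Omega)
\]
(Theorem \ref{main}). In particular, an arbitrary measurable inclusion in $\lambda$ is found together with its holes and its contrast. By comparison, bounded measurable conductivities in three dimensions are not determined by their boundary data \cite{OA2}. Corollary \ref{inclusion} treats partial measurements, and Theorem \ref{harmonic} the time-harmonic problem.

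The method has three steps. First, weighted least squares problems yield the exterior values of the solutions of a Cauchy--Riemann system on each plane through the body. Second, for each point, a linear equation on the family of planes through that point yields one component of these solutions in the interior. Third, a Wronskian gives the ratio $\lambda/\mu$, and a linear system on each plane gives $\mu$.

Several ingredients are taken from earlier work. The representation of displacements by four potentials and its use for exponential solutions go back to \cite{AITY,ER}. We handle bounded coefficients by convexified weights and smoothed amplitudes as in \cite{ST,KU}. The complex structure on the space of planes was used for Yang--Mills fields in \cite{HN,Es}. Three physical polarizations also enter the uniqueness proof in \cite{DDDZ}, and harmonic gradients are used to separate $\mu$ from $\lambda$ in \cite{GHP}. We do not use any of the uniqueness theorems above.

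\medskip
Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary and outer normal $n$. The boundary is split into a clamped part $\GD$ and a non-empty open part $\GN$. The Lam\'e parameters $\lambda,\mu\in L^\infty(\Omega)$ are real and, for some $c>0$,
\begin{equation}\label{convex}
\mu\ge c,\qquad 3\lambda+2\mu\ge c.
\end{equation}
With $\hat\nabla u=\frac12(\nabla u+(\nabla u)^T)$, a load $g\in L^2(\GN)^3$ produces the displacement $u=u^g$ given by
\begin{equation}\label{direct}
\left\{\begin{array}{rcll}
Lu:=\nabla\cdot\big(\lambda(\nabla\cdot u)I+2\mu\hat\nabla u\big)&=&0&\text{in }\Omega,\\
\big(\lambda(\nabla\cdot u)I+2\mu\hat\nabla u\big)n&=&g&\text{on }\GN,\\
u&=&0&\text{on }\GD.
\end{array}\right.
\end{equation}
In weak form, $u\in\mathcal V=\{v\in H^1(\Omega)^3: v|_{\GD}=0\}$ and
\[
\mathfrak a(u,v):=\int_\Omega 2\mu\,\hat\nabla u:\hat\nabla v+\lambda\,\nabla\cdot u\,\nabla\cdot v\,dx=\int_{\GN}g\cdot v\,ds\qquad(v\in\mathcal V).
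\]
Either $\GD$ has non-empty interior, or $\GD=\emptyset$. In the second case, loads are orthogonal to the rigid motions and displacements are taken modulo rigid motions. The Neumann-to-Dirichlet operator is $\Lambda(\lambda,\mu)g=u^g|_{\GN}$.

For $f,f'\in H^{1/2}(\partial\Omega)^3$ we put $\cE(f,f')=\mathfrak a(u,u')$, where $Lu=0$, $u|_{\partial\Omega}=f$, and $u'$ is any extension of $f'$. If $\GN=\partial\Omega$, this symmetric form is obtained from the data, since for real $f$
\[
\cE(f,f)=\sup_g\big(2\langle g,f\rangle-\langle g,\Lambda(\lambda,\mu)g\rangle\big).
\]

\begin{remark}
Our task is to compute $\lambda(x)$ and $\mu(x)$ at almost every $x\in\Omega$ from $\Lambda(\lambda,\mu)$. We call a quantity \emph{known} once it has been expressed through this operator.
\end{remark}

\section{Reconstruction method}

Unless stated otherwise, $\GN=\partial\Omega$ and $\mu\in C^{1,1}(\overline\Omega)$. Fields are complex valued, and $\cE$, the dot product and the cross product are extended bilinearly. Norms without a subscript are $L^2$ norms, and $B_r$ is the ball of radius $r$ about the origin.

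\subsection{Boundary values and weighted estimates}

For $u\in H^1_{\rm loc}$ the product rule gives, in the sense of distributions,
\begin{equation}\label{Lform}
Lu=\nabla\big((\lambda+2\mu)\nabla\cdot u+2\nabla\mu\cdot u\big)-\nabla\times(\mu\nabla\times u)-2(\nabla^2\mu)u-2(\nabla\cdot u)\nabla\mu .
\end{equation}
We first use this formula to find $\mu$ and $\nabla\mu$ on the boundary.

\begin{lemma}\label{boundary}
Let $x_0\in\partial\Omega$, $v_t(x)=\nabla|x-x_0-tn(x_0)|^{-1}$ and $k_t=|v_t|^2$. Then
\[
\mu(x_0)=\lim_{t\downarrow0}\frac{t^3}{2\pi}\cE(v_t,v_t),\qquad
\partial_n\mu(x_0)=\lim_{t\downarrow0}\frac{t^2}{\pi}\Big(\int_{\partial\Omega}\mu\,\partial_nk_t\,ds-\cE(v_t,v_t)\Big).
\]
\end{lemma}

\begin{proof}
The divergence and curl of $v_t$ vanish, so \eqref{Lform} gives $\|Lv_t\|_{H^{-1}(\Omega)}\le C\|v_t\|$. Hence the solution with the boundary values of $v_t$ is $v_t+r_t$ with $\|r_t\|_{H^1_0}\le C\|v_t\|$, and
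\[
\cE(v_t,v_t)-\mathfrak a(v_t,v_t)=-\langle Lv_t,r_t\rangle=O(\|v_t\|^2)=O(t^{-1}).
\]
Moreover, $\mathfrak a(v_t,v_t)=\int_\Omega2\mu|\nabla v_t|^2=\int_\Omega\mu\Delta k_t$. Since $\Delta\mu$ is bounded, Green's formula yields
\[
\cE(v_t,v_t)=\int_{\partial\Omega}(\mu\,\partial_nk_t-k_t\,\partial_n\mu)\,ds+O(t^{-1}).
\]
Here $k_t=|x-x_0-tn(x_0)|^{-4}$. Rescaling by $t$ shows that $t^2k_t/\pi$ and $t^3\partial_nk_t/(2\pi)$ are bounded in $L^1(\partial\Omega)$ and converge to the Dirac measure at $x_0$.
\end{proof}

After a dilation we may assume $\overline\Omega\subset B_{1/2}$. We apply Whitney's extension theorem to the known boundary values of $\mu$ and $\nabla\mu$ and cut off. This extends $\mu$ to a positive function in $C^{1,1}(\R^3)$ which is known outside $\Omega$ and equals $1$ outside $B_{1/2}$. We extend $\lambda$ by zero.

We write a rotation $Q\in\SO$ in columns as $Q=(\operatorname{Re}\theta,\operatorname{Im}\theta,\eta)$, so that
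\begin{equation}\label{frame}
\theta\cdot\theta=\theta\cdot\eta=0,\qquad\theta\cdot\bar\theta=2,\qquad\theta\times\eta=i\theta,\qquad\theta\times\bar\theta=-2i\eta .
\end{equation}
The associated coordinates and Cauchy--Riemann operator are
\[
z=y_1+iy_2=\theta\cdot x,\qquad h=\eta\cdot x,\qquad D=\theta\cdot\nabla=2\partial_{\bar z}.
\]
Convolution in $z$ with $1/(2\pi z)$ is denoted by $\cC$. It inverts $D$ on compactly supported distributions. We work in a cylinder $\cZ$ and observe on a shell $\cO$, which does not meet $B_{1/2}$:
\[
\cZ=\{|z|<2,\ |h|<2\},\qquad\cO=\cZ\setminus\{|z|\le1,\ |h|\le1\}.
\]

Let $\varphi=\tau y_1+\sigma y_1^2/2$ with $\tau\in\R$ and $\sigma\ge1$, and let $T$ be a Fourier multiplier in $(y_2,h)$ with real symbol. For $f\in C_c^\infty$ and $\tilde f=e^\varphi f$, one integration by parts gives
\begin{equation}\label{carleman}
\|e^\varphi(\partial_{y_1}+T)f\|^2=\|\partial_{y_1}\tilde f\|^2+\|(T-\varphi')\tilde f\|^2+\sigma\|\tilde f\|^2\ge\sigma\|e^\varphi f\|^2 .
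\end{equation}
For $T=i\partial_{y_2}$ this is an estimate for $D$, which also holds on each plane.

\begin{lemma}\label{weighted}
Let $|\tau|\ge4\sigma$. The following hold with an absolute constant $C$.
\begin{itemize}
\item[a)] There is a linear map $G:L^2(\cZ)\to H^1(\cZ)$ with $\Delta Gg=g$ and
\[
\|e^{-\varphi}\nabla Gg\|+|\tau|\,\|e^{-\varphi}Gg\|\le C\sigma^{-1/2}\|e^{-\varphi}g\|.
\]
\item[b)] If $f\in L^2$ and $g\in(L^2)^3$ have compact support in $\cZ$ and $\Delta f=\nabla\cdot g$, then $\|e^\varphi f\|\le C\sigma^{-1/2}\|e^\varphi g\|$.
\end{itemize}
\end{lemma}

\begin{proof}
a) By reflection we may take $\tau>0$. Extend $g$ by zero to the slab $|y_1|<2$, and let $T=(-\partial_{y_2}^2-\partial_h^2)^{1/2}$. By \eqref{carleman} and duality, $(\partial_{y_1}-T)k=g$ has a solution, linear in $g$, with $\|e^{-\varphi}k\|\le\sigma^{-1/2}\|e^{-\varphi}g\|$. Put
\[
Gg(y_1)=\int_{-2}^{y_1}e^{-(y_1-t)T}k(t)\,dt .
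\]
Then $(\partial_{y_1}+T)Gg=k$, so $\Delta Gg=g$. Since $\varphi'\ge\tau/2$ on the slab, Young's inequality gives $\|(T+\tau/2)e^{-\varphi}Gg\|\le\|e^{-\varphi}k\|$. The remaining derivative is $\partial_{y_1}Gg=k-TGg$.

b) For every $k\in L^2(\cZ)$ we have $\int fk=\int f\Delta Gk=-\int g\cdot\nabla Gk$. Now apply a).
\end{proof}

\subsection{A Cauchy--Riemann system on planes}

We set
\[
m=\sqrt\mu,\qquad b=\frac{\nabla m}{m},\qquad H=\frac{\nabla^2\mu}{\mu},\qquad\gamma=\frac{\mu}{\lambda+2\mu},\qquad\kappa=1-\gamma,\qquad\beta=b\cdot\theta .
\]
All of these are bounded, and so is $1/\gamma$. For $F=(F_1,F_2,F_3)^T$ let
\[
q=\gamma(F_2-4\beta F_1),\qquad N=F_1H\theta+(2q-F_2)b .
\]
The amplitudes of exponentially growing displacements will be described by the system
\begin{equation}\label{CR}
DF=AF,\qquad AF:=\big(\beta F_1+\tfrac12(q-F_2),\ \theta\cdot N,\ \eta\cdot N\big)^T .
\end{equation}
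The matrix $A(x,Q)$ is a polynomial in $Q$ with bounded coefficients, for which we fix bounded Borel representatives. Outside $B_{1/2}$ it equals a constant matrix $A_0$. With the standard basis $e_1,e_2,e_3$ of $\C^3$,
\begin{equation}\label{trace}
\operatorname{tr}A=(1-2\gamma)\beta+(2\gamma-1)\beta=0,\qquad Ae_3=0 .
\end{equation}

We first study one plane. Let $\mathbb D_r=\{|z|<r\}$ and $\mathbb A=\{1<|z|<2\}$.

\begin{lemma}\label{plane}
Let $A,A'$ be measurable $3\times3$ matrix functions on $\C$, bounded by $M$ and equal to $A_0$ outside $\mathbb D_{1/2}$. The following hold with constants depending only on $M$.
\begin{itemize}
\item[a)] For $f\in L^2(\mathbb D_2)^3$, exactly one solution $F=P_Af\in L^2(\mathbb D_2)^3$ of $DF=AF$ minimizes $\|F-f\|_{L^2(\mathbb A)}$. Every solution in $L^2(\mathbb D_2)^3$ satisfies
\begin{equation}\label{observe}
\|F\|_{L^2(\mathbb D_2)}+\|F\|_{W^{1,4}(\mathbb D_1)}\le C\|F\|_{L^2(\mathbb A)} .
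\end{equation}
\item[b)] $\|P_Af-P_{A'}f\|_{L^2(\mathbb D_2)}\le C\|A-A'\|_{H^{-1}(\C)}\|f\|$.
\item[c)] Let $f^1,\dots,f^K$ be the vector monomials $z^p\bar z^{p'}e_k$ of degree at most $n_0$. If $n_0$ is large enough, depending only on $M$, the $3\times K$ matrix $\mathbf F=(P_Af^1,\dots,P_Af^K)$ satisfies $\mathbf F\mathbf F^*\ge cI$ on $\mathbb D_1$, with $c>0$.
\end{itemize}
\end{lemma}

\begin{proof}
a) For $\tau=0$ and large $\sigma$, the estimate \eqref{carleman} absorbs a bounded matrix. Thus $\|F\|\le C\|(D-A)F\|$ for $F$ with compact support in $\mathbb D_3$, and the same holds for $D+A^T$. Cutting off a solution in $\mathbb A$ bounds the first term in \eqref{observe}. Interior regularity for $D$, applied twice, bounds the second. The restrictions of the solutions to $\mathbb A$ therefore form a closed subspace, and $P_Af|_{\mathbb A}$ is the orthogonal projection of $f$ onto it.

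By duality, $(D-A)R=g$ has a solution in $\mathbb D_3$ with $\|R\|\le C\|g\|$. Writing $R=\cC g+R_1$, we see that $\|g\|$ may be replaced by $\|g\|_{L^{3/2}}$. It may also be replaced by $\|g\|_{H^{-1}}$ if $g$ vanishes outside $\mathbb D_{1/2}$.

b) Let $\delta=\|A-A'\|_{H^{-1}}$ and $DF=AF$. In two dimensions, multiplication by a $W^{1,4}$ function is bounded on $H^1$ and hence on $H^{-1}$. So $(D-A')F=(A-A')F$ has $H^{-1}$ norm at most $C\delta\|F\|_{L^2(\mathbb A)}$. Consequently there is a solution $F'$ for $A'$ with
\[
\|F-F'\|_{L^2(\mathbb D_2)}\le C\delta\|F\|_{L^2(\mathbb A)} .
\]
The same holds with $A$ and $A'$ exchanged, so the two orthogonal projections differ by at most $C\delta$. For $F=P_Af$ this gives $\|F'-P_{A'}f\|_{L^2(\mathbb A)}\le C\delta\|f\|$, and \eqref{observe} proves b).

c) Given $z_0\in\mathbb D_1$ and a unit vector $\xi$, solve $(D-A)R=A\xi/(z-z_0)$ in $L^2(\mathbb D_3)^3$. Then $F=\xi+(z-z_0)R$ is a solution with $\|F\|_{H^1(\mathbb D_2)}\le C$. It is continuous, and $R\in L^2$ forces $F(z_0)=\xi$. Bounded sets of $H^1(\mathbb D_2)$ are precompact in $L^2$. So for each $\varepsilon>0$ there is a polynomial $f$, of degree bounded in terms of $M$ and $\varepsilon$, with $\|f-F\|_{L^2(\mathbb D_2)}\le\varepsilon$. As $P_AF=F$, \eqref{observe} gives $|P_Af(z_0)-\xi|\le1/2$ for small $\varepsilon$. The coefficients of $f$ are uniformly bounded, so $|\mathbf F(z_0)^*\xi|$ is uniformly bounded below.
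\end{proof}

\begin{definition}
Fix $n_0$ as in Lemma \ref{plane}, with $M$ a bound for the matrix in \eqref{CR}. For $j=1,\dots,K$, let $F^j(\cdot,Q)\in L^2(\cZ)^3$ be the solution of \eqref{CR} that minimizes $\|F-f^j\|_{L^2(\cO)}$.
\end{definition}

The minimization decouples over the planes. For $|h|<1$ we have $F^j=P_{A_{h,Q}}f^j$, where $A_{h,Q}$ is the restriction of $A(\cdot,Q)$ to the plane at height $h$, regarded as a function of $z$.

Let $Q_\vartheta$ be the frame with $\theta$ replaced by $e^{i\vartheta}\theta$. A function on $\SO$ has \emph{weight} $k$ if $f(Q_\vartheta)=e^{ik\vartheta}f(Q)$. The unitary matrix $\Sigma_\vartheta=\operatorname{diag}(e^{-i\vartheta},1,e^{-i\vartheta})$ maps the solutions of \eqref{CR} for $Q$ onto those for $Q_\vartheta$, and $\cZ$ and $\cO$ do not change. Hence
\begin{equation}\label{weights}
F^j(x,Q_\vartheta)=e^{in_j\vartheta}\Sigma_\vartheta F^j(x,Q).
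\end{equation}
Here $n_j=p-p'$ if $f^j=z^p\bar z^{p'}e_2$, and $n_j=p-p'+1$ if $f^j$ is $z^p\bar z^{p'}e_1$ or $z^p\bar z^{p'}e_3$.

Although $\lambda$ is only measurable, the $F^j$ have half a derivative with respect to the plane. This is an averaging effect in the spirit of \cite{GLPS}. From now on, $B=B_{3/4}$.

\begin{lemma}\label{half}
Each $F^j$ is bounded on $B\times\SO$ and belongs to $L^2(B;H^{1/2}(\SO))^3$.
\end{lemma}

\begin{proof}
Boundedness follows from \eqref{observe}. For a function $a$ on $\R^3$ let $\Phi a(y,Q)=a(Qy)$, with $y=(y_1,y_2,h)$. We regard $\Phi a$ as a function of $(h,Q)\in X=\R\times\SO$ with values in $H^{-1}(\C)$. The mean of $(1+\xi_1^2+\xi_2^2)^{-1}$ over the sphere $|\xi|=r$ is
\[
\frac12\int_0^\pi\frac{\sin t}{1+r^2\sin^2t}\,dt\le\min\Big(1,\frac{\pi}{4r}\Big).
\]
By Plancherel's theorem, $\Phi:H^{-1/2}(\R^3)\to L^2(X;H^{-1})$ is therefore bounded. The derivatives of $\Phi a$ in $h$ and $Q$ are combinations of $\Phi(\partial_ka)$ and $\Phi(x_l\partial_ka)$ with smooth coefficients in $Q$. So, for a fixed cutoff $\chi$, the map $a\mapsto\Phi(\chi a)$ is also bounded from $H^{1/2}(\R^3)$ to $H^1(X;H^{-1})$. By interpolation it maps $L^2(\R^3)$ to $H^{1/2}(X;H^{-1})$.

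It follows that $(h,Q)\mapsto A_{h,Q}-A_0$ lies in $H^{1/2}(X;H^{-1})$. Lipschitz maps preserve finiteness of the Gagliardo seminorm. Hence, by Lemma \ref{plane} b), $F^j$ is of class $H^{1/2}$ in $(h,Q)$, $|h|<1$, with values in $L^2(\mathbb D_1)$. By \eqref{observe} it is uniformly of class $H^1$ in $z\in\mathbb D_1$. Thus it is locally of class $H^{1/2}$ jointly in $(y,Q)$. This property is invariant under the diffeomorphism $(y,Q)\mapsto(Qy,Q)$, which proves the claim.
\end{proof}

\subsection{First step: exterior values}

In this subsection $Q$ is fixed. Let $\cS$ be the space of solutions $u\in H^1_{\rm loc}(\cZ)^3$ of $Lu=0$ with $u,\nabla\cdot u,\nabla\times u\in L^2(\cZ)$. The restrictions of these solutions to $\cZ\setminus\overline\Omega$ are known. They are the fields of the same regularity, up to $\partial\Omega$, for which
\begin{equation}\label{glue}
\int_{\cZ\setminus\Omega}2\mu\,\hat\nabla u:\hat\nabla\phi\,dx+\cE(u,\phi)=0\qquad\text{for all }\phi\in C_c^\infty(\cZ)^3 .
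\end{equation}
To a displacement $u$ we assign the seven components
\[
U(u)=(v,p,w)=\Big(mu,\ \frac{(\lambda+2\mu)\nabla\cdot u+2\nabla\mu\cdot u}{m},\ m\nabla\times u\Big).
\]
Then $U(\cS)$ is closed in $L^2(\cZ)^7$. Put $q=\gamma(p-4b\cdot v)$, which equals $m\nabla\cdot u$. By \eqref{Lform}, every $u\in\cS$ satisfies
\begin{equation}\label{first}
\begin{aligned}
\nabla\cdot v&=b\cdot v+q,&\qquad\nabla\times v&=b\times v+w,\\
\nabla\cdot w&=b\cdot w,&\nabla p-\nabla\times w&=-pb+b\times w+2Hv+4qb .
\end{aligned}
\end{equation}
We abbreviate this as $\cP(\nabla)U=\mathcal BU$. The matrix $\mathcal B$ is bounded, since no derivative of $\lambda$ occurs, and
\[
\cP(\xi)U=(\xi\cdot v,\ \xi\times v,\ \xi\cdot w,\ p\xi-\xi\times w),\qquad\cP(\xi)^T\cP(\xi)=(\xi\cdot\xi)I .
\]
By \eqref{frame}, the kernel of $\cP(\theta)$ consists of the vectors
\[
JF=\big(F_1\theta,\ F_2,\ i(F_3\theta-F_2\eta)\big),\qquad F\in\C^3 .
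\]
We have $|JF|^2=2|F|^2$, and the two definitions of $q$ agree for $U=JF$.

\begin{lemma}\label{limits}
For large $\tau$ and all $u\in\cS$,
\begin{equation}\label{apriori}
\|e^{-\tau z}U(u)\|_{L^2(\cZ)}\le C\|e^{-\tau z}U(u)\|_{L^2(\cO)}
\end{equation}
with $C$ independent of $\tau$. If $u_\tau\in\cS$ and $e^{-\tau z}U(u_\tau)$ converges weakly in $L^2(\cZ)^7$ along a sequence $\tau\to\infty$, then the limit is $JF$ for a solution $F$ of \eqref{CR}.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(\cZ)$ equal $1$ near $\cZ\setminus\cO$. Then
\[
\Delta(\chi U)=\cP(\nabla)^T\big(\mathcal B\chi U+\cP(\nabla\chi)U\big).
\]
Apply Lemma \ref{weighted} b) with $-\tau$ in place of $\tau$, and fix $\sigma$ so large that the term $\mathcal B\chi U$ is absorbed. This gives \eqref{apriori}.

The functions $U_\tau=e^{-\tau z}U(u_\tau)$ solve
\begin{equation}\label{conj}
\tau\cP(\theta)U_\tau+\cP(\nabla)U_\tau=\mathcal BU_\tau .
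\end{equation}
Division by $\tau$ shows that the limit lies in the kernel of $\cP(\theta)$, so it has the form $JF$. For $\xi=(\xi_1,\xi_2,\xi_3,\xi_4)\in\C\times\C^3\times\C\times\C^3$ put
\[
\ell\xi=(\xi_1-i\eta\cdot\xi_2,\ \theta\cdot\xi_4,\ \eta\cdot\xi_4-i\xi_3)^T .
\]
For every vector $a$ we have $\eta\cdot(a\times\theta)=ia\cdot\theta$ and $\theta\cdot(a\times\eta)=-ia\cdot\theta$. Inserting these identities gives
\[
\ell\cP(\theta)=0,\qquad\ell\cP(\nabla)JF=2DF,\qquad\ell\mathcal BJF=(2\beta F_1+q-F_2,\ 2\theta\cdot N,\ 2\eta\cdot N)^T=2AF .
\]
So \eqref{CR} follows by applying $\ell$ to \eqref{conj} and passing to the limit.
\end{proof}

For the converse we need a general existence lemma. If $\cA=\sum_k\cA_k\partial_k+\cA_0$ is a first order system, we write $\cA(\theta)=\sum_k\theta_k\cA_k$.

\begin{lemma}\label{cgo}
Let $\cA$ have bounded measurable coefficients, and let $Y_0,g\in L^2(\cZ)^4$ satisfy $2DY_0=\cA(\theta)Y_0+g$. Then, for large $\tau$, there are solutions $Y_\tau\in(H^1\cap H^2_{\rm loc})(\cZ)^4$ of $\Delta Y_\tau=\cA Y_\tau+e^{\tau z}g$ such that
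\[
e^{-\tau z}Y_\tau\to0,\qquad e^{-\tau z}\partial_kY_\tau\to\theta_kY_0\qquad\text{in }L^2(\cZ)^4\text{ as }\tau\to\infty .
\]
\end{lemma}

\begin{proof}
By dilation and mollification, choose $Y^\varepsilon\in C^\infty(\overline\cZ)^4$ with $\|Y^\varepsilon-Y_0\|+\|DY^\varepsilon-DY_0\|\le\varepsilon$. For $Y=\tau^{-1}e^{\tau z}Y^\varepsilon+R$, the equation becomes
\[
(\Delta-\cA)R=e^{\tau z}r,\qquad\|r\|\le C\varepsilon+C_\varepsilon/\tau .
\]
Fix $\sigma$ so large that $\cA G$ has norm at most $1/2$ in the weighted space of Lemma \ref{weighted} a). Then $R=G(I-\cA G)^{-1}e^{\tau z}r$ is a solution, and $\|e^{-\tau z}\nabla R\|+\tau\|e^{-\tau z}R\|\le C\|r\|$. It remains to let $\varepsilon$ tend to zero slowly enough as $\tau\to\infty$.
\end{proof}

\begin{lemma}\label{exist}
For every solution $F\in L^2(\cZ)^3$ of \eqref{CR} there are $u_\tau\in\cS$ with $e^{-\tau z}U(u_\tau)\to JF$ in $L^2(\cZ)^7$.
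\end{lemma}

\begin{proof}
For $Y=(W,\psi)$ with values in $\C^3\times\C$, put $u=W+\nabla\psi$, $d=\gamma(\nabla\cdot W-4b\cdot u)$ and
\[
\cA Y=\big(2b\times(\nabla\times W)-2(\nabla\cdot W)b+2Hu+4db,\ \ d-\nabla\cdot W\big).
\]
This operator is of first order, with bounded coefficients. If $\Delta Y-\cA Y=(k,k_0)$, then $\nabla\cdot u=d+k_0$. Since $(\lambda+2\mu)d+2\nabla\mu\cdot u=\mu\nabla\cdot W$, formula \eqref{Lform} gives
\begin{equation}\label{potential}
Lu=\nabla\big((\lambda+2\mu)k_0\big)-2k_0\nabla\mu+\mu k .
\end{equation}
In particular, $\Delta Y=\cA Y$ implies $Lu=0$ and $U(u)=m(W+\nabla\psi,\nabla\cdot W,\nabla\times W)$.

We take $Y_0=m^{-1}(W_0,F_1)$ with $W_0=\frac12F_2\bar\theta+F_3\eta+\alpha\theta$. Then $\theta\cdot W_0=F_2$, $\eta\cdot W_0=F_3$ and $\theta\times W_0=i(F_3\theta-F_2\eta)$. The equation $2DY_0=\cA(\theta)Y_0$ is equivalent to
\[
DF_1=\beta F_1+\tfrac12(q-F_2),\qquad DW_0=N+(b\cdot W_0)\theta .
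\]
The first equation, and the products of the second with $\theta$ and $\eta$, are \eqref{CR}. The product with $\bar\theta/2$ reads $D\alpha=\beta\alpha+g$, where $g\in L^2(\cZ)$ does not depend on $\alpha$. It is solved by $\alpha=m\,\cC(g/m)$, with $g$ extended by zero. Lemma \ref{cgo} now gives the result.
\end{proof}

\begin{theorem}[First step]\label{step1}
For large $\tau$, exactly one $u_\tau\in\cS$ minimizes
\begin{equation}\label{ls}
\|e^{-\tau z}U(u)-Jf^j\|_{L^2(\cO)},
\end{equation}
and $e^{-\tau z}U(u_\tau)\to JF^j$ in $L^2(\cZ)^7$ as $\tau\to\infty$. In particular, $F^j$ is known outside $\Omega$.
\end{theorem}

\begin{proof}
Existence and uniqueness follow from \eqref{apriori}. The functions $U_\tau=e^{-\tau z}U(u_\tau)$ are bounded in $L^2(\cO)^7$, hence in $L^2(\cZ)^7$. By Lemma \ref{limits} and the definition of $F^j$,
\[
\liminf_{\tau\to\infty}\|U_\tau-Jf^j\|_{L^2(\cO)}\ge\|JF^j-Jf^j\|_{L^2(\cO)} .
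\]
Lemma \ref{exist} provides competitors $\tilde U_\tau\to JF^j$. By orthogonality,
\[
\|\tilde U_\tau-U_\tau\|_{L^2(\cO)}^2=\|\tilde U_\tau-Jf^j\|_{L^2(\cO)}^2-\|U_\tau-Jf^j\|_{L^2(\cO)}^2\to0,
\]
and \eqref{apriori} gives convergence on $\cZ$. The restriction of $u_\tau$ to $\cZ\setminus\overline\Omega$ is the minimizer of \eqref{ls} under the linear constraint \eqref{glue}, which involves only known quantities.
\end{proof}

\subsection{Second step: interior values}

We now vary the frame. Let $V$ be the left-invariant complex vector field on $\SO$ with
\[
V\theta=0,\qquad V\eta=\theta,\qquad V\bar\theta=-2\eta .
\]
It acts at fixed $x$ and commutes with $D$. On vectors we use
\[
\widetilde VF=(VF_1,\ VF_2,\ VF_3-F_2)^T .
\]
The coefficients of $q$ and $N$ depend on $Q$ only as polynomials in $\theta$, and $V(\eta\cdot N)-\theta\cdot N=\eta\cdot VN$. Therefore
\begin{equation}\label{commute}
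\widetilde V(AF)=A\widetilde VF .
\end{equation}

\begin{lemma}\label{sphere}
Let $S$ be a $\C^3$-valued distribution on $\SO$ whose components have the weights $-1,0,-1$. Then $\widetilde VS=-e_3$ if and only if $S=e_2$.
\end{lemma}

\begin{proof}
Clearly $\widetilde Ve_2=-e_3$, so we must show that $\widetilde VS=0$ implies $S=0$. The adjoint of $V$ is $-\bar V$, and $[V,\bar V]=-2k$ on functions of weight $k$, as one checks on $\theta,\bar\theta,\eta$. For such functions,
\[
\|Vf\|^2=\|\bar Vf\|^2-2k\|f\|^2 .
\]
A solution of $Vf=0$ with a fixed weight is smooth by ellipticity. Hence it is zero if $k=-1$ and constant if $k=0$. Thus $S_1=0$ and $S_2$ is constant. Integrating $VS_3=S_2$ over $\SO$ gives $S_2=0$, and then $S_3=0$.
\end{proof}

We need to multiply $VF^j$ by functions that are as rough as $F^j$. Let $\cY=H^{1/2}(\SO)\cap L^\infty(\SO)$. This is a Banach algebra, stable under composition with locally Lipschitz functions. For $g\in\cY$ and $k\in H^{-1/2}(\SO)$, the product $gk$ is the functional $\phi\mapsto\langle k,g\phi\rangle$ on $\cY$. Finite sums of such products form a module over $\cY$.

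Each element of this module is determined by its action on smooth functions. Indeed, if $\phi_\varepsilon$ are mollifications of $\phi\in\cY$, then $g\phi_\varepsilon$ is bounded in $H^{1/2}$ and converges to $g\phi$ in $L^2$, hence weakly in $H^{1/2}$. Mollifying $f,g\in\cY$ also gives $V(fg)=fVg+gVf$.

By Lemma \ref{half}, $F^j(x,\cdot)\in\cY^3$ for almost every $x\in B$. So we may define
\[
a_{kl}=\det(e_3,F^k,F^l),\qquad d_{jkl}=\det(F^j,F^k,F^l),\qquad t_{jkl}=\det(\widetilde VF^j,F^k,F^l).
\]
The first two are bounded functions, and the third is a distribution on $B\times\SO$.

\begin{lemma}\label{dets}
Each of these determinants $\delta$ satisfies $D\delta=0$ on $B\times\SO$. Consequently it is known, because
\begin{equation}\label{cauchy}
\chi\delta=\cC(\delta\,D\chi)
\end{equation}
for every $\chi\in C_c^\infty(B)$ that equals $1$ near $\overline{B_{1/2}}$.
\end{lemma}

\begin{proof}
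On almost every plane the $F^j$ are $W^{1,4}$ solutions of \eqref{CR}. By \eqref{trace}, $e_3$ is a solution too, and $Z=F^k\times F^l$ satisfies $DZ=-A^TZ$. This proves the claim for $a_{kl}=Z\cdot e_3$ and $d_{jkl}=Z\cdot F^j$.

Let $F=F^j$. The fields $F$, $Z$, $AF$ and $A^TZ$ lie in $L^2(B;H^{1/2}(\SO))^3$, by Lemma \ref{half} and because $A$ is a polynomial in $Q$. Mollification in $x$, denoted by a subscript $\varepsilon$, commutes with $D$ and $\widetilde V$. Hence
\[
D(Z_\varepsilon\cdot\widetilde VF_\varepsilon)=-(A^TZ)_\varepsilon\cdot\widetilde VF_\varepsilon+Z_\varepsilon\cdot\widetilde V(AF)_\varepsilon .
\]
In each product, the first factor converges in $L^2_{\rm loc}(B;H^{1/2})$ and the second in $L^2_{\rm loc}(B;H^{-1/2})$. So the products converge as distributions, and \eqref{commute} gives
\[
Dt_{jkl}=-(A^TZ)\cdot\widetilde VF+Z\cdot A\widetilde VF=0 .
\]
Finally, $\chi\delta$ has compact support and $D(\chi\delta)=\delta D\chi$. In the coordinates $(z,h,Q)$, convolution in $z$ yields \eqref{cauchy}. Its right-hand side is known by Theorem \ref{step1}.
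\end{proof}

\begin{theorem}[Second step]\label{step2}
For almost every $x\in B$, the linear system
\begin{equation}\label{linear}
\sum_{j=1}^K\big(d_{jkl}(x,\cdot)\,Vc_j+t_{jkl}(x,\cdot)\,c_j\big)=-a_{kl}(x,\cdot),\qquad k,l=1,\dots,K,
\end{equation}
has a solution with $c_j\in\cY$ of weight $-n_j$. Every such solution satisfies
\begin{equation}\label{firstrow}
\sum_{j=1}^Ka_{kj}(x,\cdot)\,c_j=F_1^k(x,\cdot),\qquad k=1,\dots,K .
\end{equation}
\end{theorem}

\begin{proof}
Let $\mathbf F=(F^1,\dots,F^K)(x,\cdot)$ and $S=\mathbf Fc$. By the product rule, \eqref{linear} says that
\[
(F^k\times F^l)\cdot(\widetilde VS+e_3)=0\qquad\text{for all }k,l .
\]
The matrix $\mathbf Z$ with columns $F^k\times F^l$, $k<l$, satisfies $\mathbf Z\mathbf Z^*=\operatorname{cof}(\mathbf F\mathbf F^*)$. This is uniformly positive by Lemma \ref{plane} c), so $\mathbf Z$ has a right inverse with entries in $\cY$. Thus \eqref{linear} is equivalent to $\widetilde VS=-e_3$. By \eqref{weights} the components of $S$ have the weights $-1,0,-1$. So, by Lemma \ref{sphere}, \eqref{linear} is equivalent to $\mathbf Fc=e_2$.

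One solution is $c=\mathbf F^*(\mathbf F\mathbf F^*)^{-1}e_2$. It lies in $\cY^K$ and has the required weights by \eqref{weights}. For every solution, $\sum_ja_{kj}c_j=\det(e_3,F^k,e_2)=F_1^k$.
\end{proof}

\begin{remark}
The degree $n_0$ is used only through the lower bound for $\mathbf F\mathbf F^*$. Since $\det(\mathbf F\mathbf F^*)=\frac16\sum|d_{jkl}|^2$ is known, this bound can be checked from the data. No a priori bounds for $\lambda$ and $\mu$ are needed.
\end{remark}

\subsection{Third step: the Lam\'e parameters}

For almost every plane with $|h|<1/2$, we now know the vector $s=(F_1^1,\dots,F_1^K)$ and the $a_{kl}$ on the disc in which the plane meets $B$. They are of class $W^{1,4}$ there, and $|s|$ and $\sum|a_{kl}|^2$ are bounded below by Lemma \ref{plane} c). For $f\in\C^K$ let $\langle f\rangle=\bar s\cdot f/|s|^2$, and put
\[
r_j=F_2^j-2\beta s_j,\qquad\zeta=\langle r\rangle,\qquad r^0_l=|s|^{-2}\sum_k\bar s_ka_{kl},\qquad\nu=\langle Ds\rangle .
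\]
Then $r^0$ and $\nu$ are known on the disc, and $\zeta$ is known outside $B_{1/2}$.

\begin{theorem}[Third step]\label{step3}
On almost every such disc the following hold.
\begin{itemize}
\item[a)] The functions $\kappa$ and $\gamma=1-\kappa$ are given by
\begin{equation}\label{wronski}
\kappa\,a_{kl}=2(s_lDs_k-s_kDs_l),\qquad k,l=1,\dots,K .
\end{equation}
\item[b)] Let
\[
\alpha_0=\frac{2\kappa\nu^2}{\gamma^2}-\langle Dr^0\rangle,\qquad\alpha_1=2\nu\Big(\frac{\kappa^2}{\gamma^2}-1\Big),\qquad\alpha_2=\frac\kappa2\Big(\frac{\kappa^2}{\gamma^2}-1\Big).
\]
The linear problem
\begin{equation}\label{riccatilin}
D\phi_1=-\alpha_2\phi_2,\quad D\phi_2=\alpha_0\phi_1+\alpha_1\phi_2\ \text{ on the disc},\qquad\phi_2=\zeta\phi_1\ \text{ outside }B_{1/2}
\end{equation}
has nonzero solutions in $W^{1,4}$. For each of them, $\phi_1\ne0$ almost everywhere and
\[
\beta=-\frac1\gamma\Big(\nu+\frac{\kappa\phi_2}{2\phi_1}\Big).
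\]
\item[c)] $\mu=\exp(2\,\cC\beta)$ and $\lambda=\mu(\gamma^{-1}-2)$.
\end{itemize}
\end{theorem}

\begin{proof}
The function $\beta$ is Lipschitz, and $\theta\cdot H\theta=2D\beta+4\beta^2$. So the first two equations of \eqref{CR} become
\begin{equation}\label{two}
Ds=-\gamma\beta s-\tfrac12\kappa r,\qquad Dr=\gamma\beta r+2\kappa\beta^2s .
\end{equation}
Since $a_{kl}=s_kr_l-s_lr_k$, the first equation gives a).

We also have $r=r^0+\zeta s$. Applying $\langle\cdot\rangle$ to \eqref{two} gives
\[
\nu=-\gamma\beta-\tfrac12\kappa\zeta,\qquad\langle Dr^0\rangle+D\zeta+\nu\zeta=\gamma\beta\zeta+2\kappa\beta^2 .
\]
Eliminating $\beta$, we obtain $D\zeta=\alpha_0+\alpha_1\zeta+\alpha_2\zeta^2$. Here $\alpha_1,\alpha_2,\zeta$ are bounded and $\alpha_0\in L^4$. Thus $\phi_1=\exp(-\cC(\alpha_2\zeta))$ and $\phi_2=\zeta\phi_1$ solve \eqref{riccatilin}, where functions on the disc are extended by zero.

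For any solution, $\phi=\phi_2-\zeta\phi_1$ satisfies $D\phi=(\alpha_1+\alpha_2\zeta)\phi$. So $\phi\exp(-\cC(\alpha_1+\alpha_2\zeta))$ is holomorphic in $z$. It vanishes outside $B_{1/2}$, hence everywhere. Then $D\phi_1=-\alpha_2\zeta\phi_1$, so $\phi_1$ is a holomorphic function times a nowhere vanishing factor. For a nonzero solution it follows that $\zeta=\phi_2/\phi_1$ almost everywhere, which proves b).

Finally, $\log\mu$ has compact support and $D\log\mu=2\beta$. Together with the definition of $\gamma$, this gives c).
\end{proof}

Collecting the three steps, we arrive at the main result.

\begin{theorem}[Reconstruction of both Lam\'e parameters]\label{main}
Let $\GN=\partial\Omega$, and let $\lambda\in L^\infty(\Omega)$ and $\mu\in C^{1,1}(\overline\Omega)$ satisfy \eqref{convex}. Then $\lambda$ and $\mu$ are obtained from $\Lambda(\lambda,\mu)$ as follows.
\begin{enumerate}
\item Extend the parameters by means of Lemma \ref{boundary}. Minimize \eqref{ls} subject to \eqref{glue}, and let $\tau\to\infty$.
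\item Compute the determinants by \eqref{cauchy}, solve \eqref{linear}, and evaluate \eqref{firstrow}.
\item Evaluate \eqref{wronski}, solve \eqref{riccatilin}, and apply Theorem \ref{step3} b) and c).
\end{enumerate}
In particular, two such pairs with the same Neumann-to-Dirichlet operator agree almost everywhere.
\end{theorem}

\begin{proof}
The procedure is justified by Theorems \ref{step1}, \ref{step2} and \ref{step3}. For two pairs with the same data we may use the same extension and the same degree $n_0$. Each step then poses the same problem for both pairs, and its output does not depend on which solution is chosen.
\end{proof}

Next we turn to the setting of \cite{EH}: an inclusion in a homogeneous body that is clamped on part of its boundary. Both parameters may jump at the surface of the inclusion, and $\GN$ may be arbitrarily small.

\begin{corollary}[Interior of an inclusion]\label{inclusion}
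Let $\GD$ have non-empty interior. Let $\cD\Subset\Omega$ be a given smooth open set such that $\Omega\setminus\overline\cD$ is connected. Assume \eqref{convex}, that $(\lambda,\mu)$ equals known constants $(\lambda_0,\mu_0)$ outside $\cD$, and that $\mu|_\cD\in C^{1,1}(\overline\cD)$. Then $\lambda$ and $\mu$ can be reconstructed in $\cD$ from $\Lambda(\lambda,\mu)$.
\end{corollary}

\begin{proof}
For a load $g$, consider \eqref{direct} in $\Omega\setminus\overline\cD$ with Dirichlet data $f$ on $\partial\cD$. The condition $u|_{\GN}=\Lambda(\lambda,\mu)g$ is a linear equation for $f$. By unique continuation for constant coefficients, its only solution is $f^g=u^g|_{\partial\cD}$. Subtracting the energy in $\Omega\setminus\cD$ from $\langle g,\Lambda(\lambda,\mu)g\rangle$ gives $\cE_\cD(f^g,f^g)$, where $\cE_\cD$ is the form $\cE$ of the body $\cD$.

The $f^g$ are dense in $H^{1/2}(\partial\cD)^3$. Indeed, let $\phi\in H^{-1/2}(\partial\cD)^3$ annihilate them, and let $w\in\mathcal V$ solve $\mathfrak a(w,v)=\langle\phi,v|_{\partial\cD}\rangle$ for all $v\in\mathcal V$. Testing with $u^g$ shows that $w=0$ on $\GN$, where its traction also vanishes. Hence $w=0$ outside $\cD$. Then $w=0$ in $\cD$ by uniqueness for the Dirichlet problem, and so $\phi=0$.

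Thus $\cE_\cD$ is known, and the procedure of Theorem \ref{main} applies to each component of $\cD$.
\end{proof}

\begin{remark}
Suppose in addition that $\lambda\ge\lambda_0>0$, that $\mu\ge\mu_0$, and that the inner trace of $\mu$ on $\partial\cD$ exceeds $\mu_0$. Then $\cD$ need not be given. By \cite[Theorem 2.1]{EH}, the monotonicity test returns a set between the inner and the outer support of $(\lambda-\lambda_0,\mu-\mu_0)$. This set lies in $\overline\cD$ and contains an inner collar of $\partial\cD$, so filling its holes gives $\cD$. Corollary \ref{inclusion} then recovers the material inside.
\end{remark}

\subsection{Time-harmonic measurements}

Let $\omega>0$, and let $\rho\in L^\infty(\Omega)$ be a real density, extended by zero. We put $L_\rho=L+\omega^2\rho$ and assume that the Dirichlet problem for $L_\rho$ in $\Omega$ is uniquely solvable. The data are now the Dirichlet-to-Neumann form
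\[
\cE_\rho(f,f')=\mathfrak a(u,u')-\omega^2\int_\Omega\rho\,u\cdot u'\,dx,\qquad L_\rho u=0,\quad u|_{\partial\Omega}=f,\quad u'|_{\partial\Omega}=f'.
\]

\begin{theorem}\label{harmonic}
Let $\lambda,\rho\in L^\infty(\Omega)$ and $\mu\in C^{1,1}(\overline\Omega)$, and assume \eqref{convex}. Then all three parameters can be reconstructed from $\cE_\rho$.
\end{theorem}

\begin{proof}
The proof of Lemma \ref{boundary} is unchanged, as the density contributes $O(\|v_t\|^2)$. In \eqref{first} and in $\cA$, the matrix $H$ is replaced by $H-\omega^2\rho I/(2\mu)$. This changes $N$ by a multiple of $\theta$ and leaves \eqref{CR} as it is. So the procedure of Theorem \ref{main}, with $L_\rho$ and $\cE_\rho$ in place of $L$ and $\cE$, gives $\lambda$ and $\mu$.

To find $\rho$, let $f$ be a smooth function of $h$, and consider the shear field $u^0_\tau=e^{\tau z}f(h)\eta/m$. We rewrite \eqref{Lform} as
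\[
Lu=m\Delta(mu)-(m\Delta m)u+\nabla\big((\lambda+\mu)\nabla\cdot u+\nabla\mu\cdot u\big)-(\nabla^2\mu)u-(\nabla\cdot u)\nabla\mu .
\]
Since $\Delta(mu^0_\tau)=e^{\tau z}f''\eta$ and $\nabla\cdot u^0_\tau=e^{\tau z}\partial_h(f/m)$, we get
\[
L_\rho u^0_\tau=\nabla(e^{\tau z}g_0)+e^{\tau z}g_1
\]
with bounded $g_0,g_1$ that do not depend on $\tau$. By \eqref{potential} there is a bounded $g$, independent of $\tau$, such that $\Delta Y=\cA Y+e^{\tau z}g$ implies $L_\rho(u^0_\tau+W+\nabla\psi)=0$. The equation $2DY_0=\cA(\theta)Y_0+g$ is solvable in $L^2(\cZ)^4$ by \eqref{carleman} and duality. Let $\psi_0$ be the last component of $Y_0$. Lemma \ref{cgo} gives $u^*_\tau\in\cS$ such that $e^{-\tau z}U(u^*_\tau-u^0_\tau)$ is bounded in $L^2(\cZ)^7$ and
\begin{equation}\label{shear}
e^{-\tau z}u^*_\tau\to f\eta/m+\psi_0\theta\qquad\text{in }L^2(\cZ)^3 .
\end{equation}

Now let $u_\tau\in\cS$ minimize $\|e^{-\tau z}U(u-u^0_\tau)\|_{L^2(\cO)}$. Its trace on $\partial\Omega$ is known. Comparison with $u^*_\tau$ shows that $e^{-\tau z}U(u_\tau-u^*_\tau)$ is bounded in $L^2(\cO)^7$. By Lemma \ref{limits} and \eqref{shear}, $e^{-\tau z}u_\tau$ is bounded in $L^2(\cZ)^3$, and each weak limit differs from $f\eta/m$ by a field parallel to $\theta$.

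Finally, we carry out the construction of \eqref{shear} for the operator $L$, which is now known, with $f=1$ and with $-\theta$ in place of $\theta$. This gives known solutions of $Lu'_\tau=0$ for which $e^{\tau z}u'_\tau$ converges strongly to $\eta/m$ plus a field parallel to $\theta$. Since $\theta\cdot\theta=\theta\cdot\eta=0$,
\[
(\cE-\cE_\rho)(u_\tau,u'_\tau)=\omega^2\int_\Omega\rho\,u_\tau\cdot u'_\tau\,dx\longrightarrow\omega^2\int_\Omega\frac{\rho(x)}{\mu(x)}f(\eta\cdot x)\,dx .
\]
The left-hand side is known. Taking $f(h)=e^{-ikh}$ for all $k\in\R$ and all $\eta$ gives the Fourier transform of $\rho/\mu$.
\end{proof}

\section{Conclusion and Outlook}

Both Lam\'e parameters of a three-dimensional body, and its density if a positive frequency is used, can be computed from boundary data by linear problems and explicit formulas. No regularity of $\lambda$ or $\rho$ is needed, because they enter the first order system \eqref{first} without derivatives and because averaging over planes supplies the half derivative used in the second step.

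The shear modulus must be of class $C^{1,1}$, apart from the jump allowed in Corollary \ref{inclusion}, and we do not claim that this is optimal. Partial measurements are treated only when the material around the inclusion is known. The results concern exact data, and the weight $e^{-\tau z}$ in the first step will amplify noise. A rule for choosing $\tau$ from the noise level, and a numerical comparison with the monotonicity tests, remain to be worked out.

\end{document}
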